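\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Jcal}{\mathcal{J}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Minimizing Cones with Unbounded Topology]{Minimizing Cones with Unbounded Topology for the One-Phase Free Boundary Problem}
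\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that isolated singularities of energy-minimizing free boundaries can be arbitrarily complicated. If $k$ is large and $n\geq e^{Ck}$, there is a minimizing homogeneous solution of the one-phase problem in $\R^n$ whose free boundary meets the unit sphere in $k$ smooth components. Moreover, the number of topological types of minimizing cones in $\R^n$ with an isolated singularity grows faster than any power of $n$, both for the one-phase problem and for area-minimizing hypersurfaces. None of these examples is isoparametric. Minimality comes from a general criterion, based on Hardy's inequality, which asks only that the link be regular at the scale $8/(n-2)$.
\end{abstract}
\maketitle

\section{Introduction}
\label{Sintro}

Singularities of minimizers in the one-phase free boundary problem are modeled on cones, as they are for area-minimizing hypersurfaces, and in both theories few minimizing cones are known. Hines-Kolesar-McGrath \cite{HKM} used gluing methods to produce one-phase cones in $\R^3$ and $\R^4$ with many free boundary components, answering a question of Jerison-Kamburov \cite{JK}. Their cones are unstable, so they never appear as singularities of minimizers. This article shows that in high dimensions the same complexity does occur for minimizers.

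Recall that the Alt-Caffarelli functional \cite{AC} is
\[
J(u,B)=\int_B\big(|\nabla u|^2+\chi_{\{u>0\}}\big)\,dx .
\]
A nonnegative $u\in H^1_{\mathrm{loc}}(\R^n)$ is \emph{minimizing} if $J(u,B)\leq J(\tilde u,B)$ for every ball $B$ and every nonnegative $\tilde u\in u+H^1_0(B)$. Suppose $\Omega\subset\Sph^{n-1}$ is a smooth connected domain and $v$ solves
\begin{equation}
\label{Eover}
\begin{cases}
\Delta v+(n-1)v=0,\quad v>0 &\text{in } \Omega,\\
v=0,\quad |\nabla v|=1 &\text{on } \partial\Omega .
\end{cases}
\end{equation}
After extending $v$ by zero, $u(x)=|x|\,v(x/|x|)$ is a critical point of $J$, called the \emph{homogeneous solution} with \emph{link} $\Omega$. Its free boundary is the cone over $\partial\Omega$, which is smooth away from the origin.

Minimizing homogeneous solutions are flat for $n\leq4$ \cite{CJK,JS}, and by recent work also for $n=5,6$ (see \cite{OA} and the survey \cite{FR}). De Silva-Jerison \cite{DJ} found a singular one in $\R^7$. Further symmetric cones, and their stability or minimality, were studied by Hong \cite{Hong}, Firester-Tsiamis-Wang \cite{FTW1,FTW2}, Firester-Tsiamis-Zhao \cite{FTZ}, and Carducci-Velichkov \cite{CaV}.

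To our knowledge, every minimizing example with smooth link found so far is \emph{isoparametric}: $\partial\Omega$ consists of leaves of an isoparametric foliation of $\Sph^{n-1}$, and \eqref{Eover} reduces to an ODE. In that case $\partial \Omega$ has at most two components, and by M\"unzner's theorem \cite{Mu} the $\Z_2$-Betti numbers of each sum to at most $12$. The examples of \cite{HKM} thus suggest the following.

\begin{question}
Must a minimizing homogeneous solution with an isolated singularity be isoparametric? Is there at least a universal bound on the number of components, or on the Betti numbers, of its link's boundary?
\end{question}

The answer to each part is no.

\begin{theorem}
\label{Tring}
There are constants $k_0,n_0,c,C>0$ such that for all $k\geq k_0$ and $n\geq n_0$ there is a domain $\Omega_{k,n}\subset\Sph^{n-1}$ with real-analytic boundary and the following properties.
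\begin{enumerate}
\item $\Omega_{k,n}$ carries a solution of \eqref{Eover} and is invariant under $D_k\times O(n-2)$, where $D_k$ is the dihedral group of order $2k$.
\item $\Sph^{n-1}\setminus\Omega_{k,n}$ has exactly $k$ components, each diffeomorphic to $\overline{\B}{}^2\times\Sph^{n-3}$, and fills at most a fraction $e^{-ck}$ of the sphere.
\item If $n\geq e^{Ck}$, the homogeneous solution with link $\Omega_{k,n}$ is minimizing.
\item If $n\leq e^{ck}$, it is unstable.
\end{enumerate}
\end{theorem}

Thus every large $k$ is the number of free boundary components in the link of a minimizer, in all sufficiently high dimensions. Item (4) shows that the exponential threshold cannot be avoided for this family.

Our second family has connected free boundary. It comes with a counterpart for the area functional.

\begin{theorem}
\label{Tprod}
For each $p\geq2$ there is $m_*$ with the following property. Let $m_0,\dots,m_p\geq m_*$ be integers, and set
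\[
n=p+1+m_0+\dots+m_p,\qquad T=\Sph^{m_0}\times\dots\times\Sph^{m_p}.
\]
\begin{enumerate}
\item There is a minimizing homogeneous solution in $\R^n$ whose link has closure diffeomorphic to $\overline{\B}{}^p\times T$.
\item There is a smooth embedded hypersurface in $\Sph^{n-1}$, diffeomorphic to $\Sph^{p-1}\times T$, whose cone is area-minimizing in $\R^n$.
\end{enumerate}
\end{theorem}

The Betti numbers of $\Sph^{p-1}\times T$ sum to $2^{p+2}\geq16$, so it is not even homotopy equivalent to an isoparametric hypersurface.

\begin{corollary}
\label{Ccount}
The number of homotopy types of $\partial\Omega$, among smooth links $\Omega$ of minimizing homogeneous solutions in $\R^n$, grows faster than any power of $n$. The same holds for smooth links of area-minimizing hypercones.
\end{corollary}

Unlike those in \cite{HKM}, our examples have continuous symmetry. The dimensions are large and are not computed, and we make no claim about non-isoparametric minimizers in dimensions near seven.

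\subsection{Criteria for minimality}
The classical area-minimizing hypercones with isolated singularities \cite{BDG,Lawson,FK,Lawlor} also have isoparametric links. Many other minimal hypersurfaces in spheres are known, including hypertori similar to the case $p=2$ of Theorem \ref{Tprod}(2) \cite{CS,FT}, and Hsiang-Sterling \cite{HS} found non-isoparametric cones which are stable. We do not know of an earlier proof that such a cone minimizes.

For the area functional there is a flexible sufficient condition, Lawlor's curvature criterion \cite{Lawlor}. For the one-phase problem, minimality has been proved by building sub- and supersolutions adapted to each cone, as in \cite{DJ}. We prove a one-phase analogue of Lawlor's criterion, which needs no symmetry and no formula for $v$.

\begin{definition}
\label{dreg}
Let $v$ solve \eqref{Eover}, let $K=\Sph^{n-1}\setminus\Omega$, and let $d$ be the distance to $\Omega$. We call $v$ \emph{regular at scale $\ell$} if
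\begin{enumerate}[label=(\roman*)]
\item $|\nabla v|\geq1-v/\ell$ in $\Omega$; and
\item $d$ is smooth on $K\cap\{d\leq2\ell\}$, and $|\Delta d|\leq1/\ell$ there.
\end{enumerate}
\end{definition}

Regularity at one scale implies regularity at every smaller scale.

\begin{theorem}
\label{Tcrit}
Let $n\geq4$. If a solution $v$ of \eqref{Eover} is regular at scale $8/(n-2)$, then its homogeneous extension $u$ is minimizing. In fact
\[
J(\tilde u,B)-J(u,B)\geq\frac{(n-2)^2}{64}\int_B\frac{(\tilde u-u)^2}{|x|^2}\,dx
\]
for every ball $B$ and every nonnegative $\tilde u\in u+H^1_0(B)$.
\end{theorem}

In particular, each one-phase cone which we prove to be minimizing is the unique minimizer for its boundary values.

\subsection{Outline of the method}
A smooth critical point of a geometric functional often becomes a minimizer once a large enough penalty for deviating from it is added; see \cite{Wh,AFM} for the area functional. For a cone in $\R^n$, Hardy's inequality in the radial variable supplies such a penalty, of strength $(n-2)^2/4$. We show by a calibration on each sphere $\{|x|=r\}$ that this suffices when the link has no features smaller than about $1/n$.

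On the other hand, the natural length scale of \eqref{Eover} is $1/\sqrt n$, which is much larger. At that scale, and for functions invariant under a large group, $\Delta+(n-1)$ converges as $n\to\infty$ to an Ornstein-Uhlenbeck operator in a fixed dimension. Passing to a Gaussian problem by letting the dimension grow is a familiar device, going back to Wiener and used by Perelman; see \cite{Da}. The limits which arise here are of the kind that describe self-shrinkers of mean curvature flow and self-similar flames \cite{CV}. Solutions of \eqref{Eover} which remain smooth in this limit, however complicated, yield minimizing cones for large $n$.

For Theorem \ref{Tring} we reduce to two variables and remove $k$ exponentially small disks centered on a circle. As in \cite{HKM}, the starting point is a solution of the linear equation with logarithmic singularities, that is, an LD solution in the sense of Kapouleas \cite{Kap}. The radius of the circle is not fixed by symmetry and is determined by a balancing condition. We correct the disks using their exterior conformal maps, with estimates uniform in $n$. For Theorem \ref{Tprod} we perturb a round ball in Gaussian space.

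\subsection{Outline of the paper}
Section \ref{Snot} collects elementary facts. Section \ref{Scrit} proves Theorem \ref{Tcrit} and the version of Lawlor's criterion that we need. Section \ref{SLD} constructs the LD solutions, and Section \ref{Spert} perturbs them to prove Theorem \ref{Tring}. Section \ref{Sprod}, which is independent of Sections \ref{SLD} and \ref{Spert}, proves Theorem \ref{Tprod} and Corollary \ref{Ccount}.

\section{Elementary Geometry and Notation}
\label{Snot}

\subsection{Conventions}
We write $B_r(z)$ for a Euclidean ball, and $B_r=B_r(0)$. We use Schauder and $L^p$ estimates and the Schauder fixed point theorem as in \cite{GT}. We also use the theorem of Kinderlehrer-Nirenberg \cite{KN}: if $\partial\Omega$ is $C^1$ and $v\in C^2(\overline\Omega)$ solves \eqref{Eover}, then $\partial\Omega$ is real-analytic.

\begin{lemma}
\label{Lgrad}
If $v$ solves \eqref{Eover}, then $|\nabla v|^2+v^2\leq1$ in $\Omega$.
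\end{lemma}
\begin{proof}
The function $|\nabla u|^2=|\nabla v|^2+v^2$ is subharmonic and homogeneous of degree zero on the cone over $\Omega$. It is therefore subharmonic on $\Omega$, and it equals $1$ on $\partial\Omega$.
\end{proof}

\subsection{The symmetries}
\label{ssSym}
Let $G\leq O(n)$ be compact and let $\pi:\Sph^{n-1}\to\Sph^{n-1}/G$ be the quotient map. On the union of the principal orbits, $\pi$ is a Riemannian submersion. Let $\omega$ be the function on the quotient which gives the volume of the orbits. We use the following standard facts \cite{HL}. First,
\begin{equation}
\label{Equot}
\Delta(f\circ\pi)=\big(\omega^{-1}\dv(\omega\nabla f)\big)\circ\pi,
\qquad |\nabla(f\circ\pi)|=|\nabla f|\circ\pi .
\end{equation}
Second, the distance to a $G$-invariant set can be computed in the quotient. Third, for a hypersurface $\Sigma'$ in the principal part of the quotient, $\pi^{-1}(\Sigma')$ is minimal if and only if $\Sigma'$ is stationary for the weighted area $\int_{\Sigma'}\omega$.

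\section{Criteria for Minimality}
\label{Scrit}

Throughout this section $n\geq4$ and $\kappa=(n-2)/8$, so that
\begin{equation}
\label{Ekappa}
\tfrac14(n-2)^2=16\kappa^2,\qquad n-1\leq12\kappa .
\end{equation}

\subsection{The Alt-Caffarelli functional}
Let $v$ be regular at scale $1/\kappa$, and extend it by zero to $K$. In the next two lemmas, $f\in H^1(\Sph^{n-1})$ is any function with $v+f\geq0$.

\begin{lemma}[The positive phase]
\label{Lin}
\[
\int_\Omega\big(|\nabla f|^2+15\kappa^2f^2\big)\geq\kappa\int_{\partial\Omega}f^2+\big|\Omega\cap\{f=-v\}\big| .
\]
\end{lemma}
\begin{proof}
The outward unit normal of $\Omega$ is $-\nabla v$, so the divergence theorem gives
\[
-\int_\Omega\nabla(f^2)\cdot\nabla v=\int_{\partial\Omega}f^2-(n-1)\int_\Omega vf^2 .
\]
Completing the square,
\[
\int_\Omega|\nabla f|^2=\kappa\int_{\partial\Omega}f^2+\int_\Omega\Big(|\nabla f+\kappa f\nabla v|^2-\big(\kappa(n-1)v+\kappa^2|\nabla v|^2\big)f^2\Big).
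\]
By Lemma \ref{Lgrad} and \eqref{Ekappa}, $\kappa(n-1)v+\kappa^2|\nabla v|^2\leq13\kappa^2$. It therefore suffices to show that
\[
I:=|\nabla f+\kappa f\nabla v|^2+2\kappa^2f^2\geq1\quad\text{a.e. on }\Omega\cap\{f=-v\}.
\]
Almost everywhere on this set $\nabla f=-\nabla v$, so with $t=\kappa v$ we have $I=(1+t)^2|\nabla v|^2+2t^2$. If $t\geq1$, then $I\geq2$. If $t\leq1$, then Definition \ref{dreg}(i) gives $I\geq(1-t^2)^2+2t^2\geq1$.
\end{proof}

\begin{lemma}[The zero phase]
\label{Lout}
\[
\int_K\big(|\nabla f|^2+15\kappa^2f^2\big)+\big|K\cap\{f>0\}\big|\geq\int_{\partial\Omega}(2f-\kappa f^2).
\]
\end{lemma}
\begin{proof}
On the collar $K\cap\{\kappa d\leq\pi/2\}$, put
\[
\mathsf c=\cos\kappa d,\qquad \mathsf s=\sin\kappa d,\qquad \mathsf e=\Delta d/\kappa\in[-1,1].
\]
The vector field $X=\mathsf c\,\nabla d$, extended by zero, is Lipschitz on $K$. It equals the inward unit normal of $K$ on $\partial\Omega$. By the divergence theorem it suffices to show that
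\[
I:=|\nabla f|^2+15\kappa^2f^2+\chi_{\{f>0\}}+\dv\big((2f-\kappa f^2)X\big)\geq0\quad\text{a.e. on }K .
\]
This is clear outside the collar, and $I=0$ almost everywhere on $\{f=0\}$. At the remaining points $t:=\kappa f$ is positive, and
\begin{align*}
I&=|\nabla f|^2+15t^2+1+2(1-t)\,\mathsf c\,\nabla d\cdot\nabla f+(2t-t^2)(\mathsf{ce}-\mathsf s)\\
&\geq1-\mathsf c^2(1-t)^2+15t^2+(2t-t^2)(\mathsf{ce}-\mathsf s)\\
&\geq\mathsf s^2-2t(\mathsf s+\mathsf c-\mathsf c^2)+12t^2 .
\end{align*}
Since $\mathsf c-\mathsf c^2\leq1-\mathsf c\leq\mathsf s$, we conclude that $I\geq\mathsf s^2-4t\mathsf s+12t^2\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tcrit}]
Let $U=\tilde u-u$, extended by zero. Write $U(r\vartheta)=rf_r(\vartheta)$ for $\vartheta\in\Sph^{n-1}$. For almost every $r$ we have $f_r\in H^1(\Sph^{n-1})$ and $v+f_r\geq0$. The distribution $\Delta u$ is surface measure on $\partial\{u>0\}$, so
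\[
\int\nabla u\cdot\nabla U=-\int_0^\infty r^{n-1}\int_{\partial\Omega}f_r\;dr .
\]
Hardy's inequality $\int(\partial_rU)^2\geq\frac14(n-2)^2\int U^2/|x|^2$ gives
\[
\int|\nabla U|^2\geq\int_0^\infty r^{n-1}\int_{\Sph^{n-1}}\big(|\nabla f_r|^2+16\kappa^2f_r^2\big)\,dr .
\]
Therefore $J(\tilde u,B)-J(u,B)\geq\int_0^\infty r^{n-1}Q(f_r)\,dr$, where
\begin{multline*}
Q(f)=\int_{\Sph^{n-1}}\big(|\nabla f|^2+16\kappa^2f^2\big)-2\int_{\partial\Omega}f\\
+\big|K\cap\{f>0\}\big|-\big|\Omega\cap\{f=-v\}\big| .
\end{multline*}
Adding Lemmas \ref{Lin} and \ref{Lout} shows that $Q(f)\geq\kappa^2\int_{\Sph^{n-1}}f^2$, and the theorem follows.
\end{proof}

\subsection{The area functional}
The next statement is a non-sharp form of Lawlor's criterion \cite{Lawlor}. We include a proof by subcalibration in the manner of De Philippis-Paolini \cite{DP}.

\begin{prop}
\label{Parea}
Let $\Omega\subset\Sph^{n-1}$ be a smooth domain, and let $d$ be the signed distance to $\partial\Omega$, negative in $\Omega$. Suppose $d$ is smooth and $|\Delta d|\leq\kappa^2|d|$ on $\{|d|\leq2/\kappa\}$. Then the cone over $\partial\Omega$ is area-minimizing.
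\end{prop}
\begin{proof}
Let $\gamma$ be the truncation of $\kappa d$ to $[-\pi/2,\pi/2]$. Extend the unit vector field $X=\cos\gamma\,\nabla d+\sin\gamma\,\partial_r$ from $\Sph^{n-1}$ to $\R^n\setminus\{0\}$ so that it is homogeneous of degree zero. Then $X$ is locally Lipschitz away from the origin. Where $|\gamma|=\pi/2$, we have $r\dv X=(n-1)\sin\gamma$ almost everywhere. Elsewhere
\[
r\dv X=(n-1-\kappa)\sin\gamma+\cos\gamma\,\Delta d,
\]
and $|\cos\gamma\,\Delta d|\leq\kappa|\gamma|\cos\gamma\leq\kappa|\sin\gamma|$. Thus $\dv X$ has the sign of $d$.

Let $E$ be the cone over $\Omega$, whose outward normal is $X$. If $E'$ has locally finite perimeter and $E'\triangle E\Subset B$, the divergence theorem gives
\[
\operatorname{Per}(E',B)-\operatorname{Per}(E,B)\geq\int_{E'\setminus E}\dv X-\int_{E\setminus E'}\dv X\geq0 . \qedhere
\]
\end{proof}

\section{LD Solutions}
\label{SLD}

\begin{convention}
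In Sections \ref{SLD} and \ref{Spert}, each of $k$ and $n$ exceeds an absolute constant, and no relation between them is assumed. All constants $c,C>0$, including those implicit in $O(\cdot)$, are absolute.
\end{convention}

\subsection{The operator $\Lcal$}
Let $D_k\times O(n-2)$ act on points $(x',x'')\in\C\times\R^{n-2}$, where $D_k$ is generated by conjugation and multiplication by $e^{2\pi i/k}$. The quotient $\Sph^{n-1}/O(n-2)$ is a two-dimensional hemisphere. We parametrize it stereographically by $z\in\C$, $|z|\leq2\sqrt n$:
\[
x'=\frac{\sigma z}{\sqrt n},\qquad|x''|=\sigma\Big(1-\frac{|z|^2}{4n}\Big),\qquad\sigma=\Big(1+\frac{|z|^2}{4n}\Big)^{-1}.
\]
The quotient metric is $\sigma^2|dz|^2/n$. The orbit volume is a constant times $a^2$, where $a=|x''|^{(n-3)/2}$. Define
\[
\Lcal=\Delta+q,\qquad q=\frac{n-1}{n}\sigma^2-\frac{\Delta a}{a},\qquad b=\sigma a,
\]
with $\Delta$ the flat Laplacian in $z$. If $v$ is $O(n-2)$-invariant and $\phi=av$, then \eqref{Equot} gives
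\begin{equation}
\label{Ered}
(\Delta_{\Sph}+n-1)v=\frac{n}{\sigma^2a}\,\Lcal\phi,\qquad
|\nabla_{\Sph}v|=\frac{\sqrt n}{b}\,|\nabla\phi|\quad\text{on }\{v=0\}.
\end{equation}
As $n\to\infty$ we have, smoothly on $\overline B_4$,
\begin{equation}
\label{Elim}
\sigma\to1,\qquad a,b\to e^{-|z|^2/4},\qquad q\to2-\tfrac14|z|^2 .
\end{equation}

We identify sets in the $z$-plane with their preimages in $\Sph^{n-1}$. In particular, a set $\{|z|>r\}$ includes the circle $\{x''=0\}$. We call $\phi$ \emph{admissible} if it is $D_k$-invariant and $\phi/a$ is a smooth function on the subset $\{|z|>3\}$ of the sphere.

\begin{lemma}
\label{Linv}
For each $D_k$-invariant $E\in L^4$ supported in $\overline B_3$, the equation $\Lcal\phi=E$ has an admissible solution $\phi=\Lcal^{-1}E$, depending linearly on $E$, with
\[
\|\Lcal^{-1}E\|_{C^{1,1/2}(B_3)}\leq C\|E\|_{L^4}.
\]
\end{lemma}
\begin{proof}
The eigenvalues of $-\Delta_\Sph$ are $j(j+n-2)$ for $j\geq0$. The eigenfunctions with $j=1$ are linear, so none is invariant under $D_k\times O(n-2)$. All other eigenvalues differ from $n-1$ by at least $n-1$. Hence $\Delta_\Sph+n-1$ is invertible on invariant $L^2$ functions, and its inverse has norm at most $1/(n-1)$.

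The volume measure of the sphere pushes forward to a multiple of $a^2\sigma^2\,dz$. By \eqref{Ered}, the bound above reads
\[
\|\sigma\phi\|_{L^2(dz)}\leq\tfrac{n}{n-1}\|E/\sigma\|_{L^2(dz)}.
\]
Interior $W^{2,4}$ estimates in $B_4$, which are uniform by \eqref{Elim}, and the Sobolev embedding finish the proof.
\end{proof}

\subsection{Rotationally invariant solutions}

\begin{lemma}
\label{Lrad}
There are an absolute constant $\delta>0$, radii $2\delta\leq R_1<R_2\leq2-2\delta$, and radial solutions $\phi_\pm$ of $\Lcal\phi_\pm=0$, such that the following hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The functions $\phi_-/a$ and $\phi_+/a$ are smooth and positive on the subsets $\{|z|\leq R_2+\delta\}$ and $\{|z|\geq R_1-\delta\}$ of the sphere, respectively.
\item On $[R_1-\delta,R_2+\delta]$ we have $\phi_\pm\geq c$, $\|\phi_\pm\|_{C^2}\leq C$, and
\[
\phi_-\phi_+'-\phi_-'\phi_+=1/r .
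\]
\item The product $\Gamma=\phi_-\phi_+$ satisfies $\Gamma'(R_1)\geq\frac14$ and $\Gamma'(R_2)\leq-\frac14$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\phi_-$ be the smooth radial solution with $\phi_-(0)=1$, and let $r_-$ be its first zero. By \eqref{Elim}, $\phi_-$ converges as $n\to\infty$ to
\[
e^{-r^2/4}\Big(1-\sum_{j\geq1}c_jr^{2j}\Big),\qquad c_1=\frac14,\quad c_{j+1}=\frac{2j-1}{(2j+2)^2}\,c_j .
\]
At $r=2$ the sum exceeds $1$. At $r=\sqrt2$ its first term is $\frac12$ and successive terms have ratio at most $\frac16$, so it is at most $\frac35$. Hence $\sqrt2+c\leq r_-<2$ for large $n$.

Let $\lambda(r)$ be the first Dirichlet eigenvalue of $\{|z|>r\}\subset\Sph^{n-1}$, a continuous increasing function of $r$. The spherical harmonic $|x'|^2-2/n$ shows that $\lambda(r_0)=2n$ for a radius $r_0$ which tends to $\sqrt2$. Testing with the function which equals $\log(|z|/r)/\log(1/r)$ for $r<|z|<1$ and $1$ for $|z|\geq1$ gives $\lambda(r)\leq Cn/\log(1/r)$ for $r<\frac12$. Thus $\lambda(r_+)=n-1$ for some $r_+\in[c,r_0]$. In particular $r_--r_+\geq c$.

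Let $\phi_+/a$ be the positive first eigenfunction of $\{|z|>r_+\}$, which depends only on $|z|$. The quantity $r(\phi_-\phi_+'-\phi_-'\phi_+)$ is constant, and it is positive at $r_+$. Normalize $\phi_+$ so that it equals $1$. Then $\phi_+(r_+)=0$ and $c\leq\phi_+'(r_+)\leq C$, so the ODE bounds $\phi_\pm$ in $C^2([r_+,r_-])$. Also
\[
\phi_+(r)=\phi_-(r)\int_{r_+}^r\frac{ds}{s\,\phi_-(s)^2}\qquad\text{for }r_+\leq r<r_- .
\]
The normalization gives $\Gamma'(r_+)=1/r_+>\frac12$ and $\Gamma'(r_-)=-1/r_-<-\frac12$. The lemma follows with $R_1=r_++2\delta$ and $R_2=r_--2\delta$, for a small absolute $\delta$.
\end{proof}

\subsection{Estimates on $\Phi_R$}
For $R\in[R_1,R_2]$, let $p_j=Re^{2\pi ij/k}$ for $0\leq j<k$. These points are at least $4R/k\geq8\delta/k$ apart.

\begin{lemma}
\label{LLD}
There is an admissible $\Phi_R$ with $\Lcal\Phi_R=2\pi\sum_j\delta_{p_j}$ for which the following hold.
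\begin{enumerate}[label=\emph{(\roman*)}]
\item $\Phi_R\geq ck$ on the circle $|z|=R+\delta$.
\item The function $h_R=\Phi_R-\log|z-R|$ has norm at most $Ck^2$ in $C^{1,1/2}(B_{\delta/k}(R))$, and is jointly continuous in $(R,z)$.
\item $h_R(R)=k\Gamma(R)+O(\log k)$ and $\nabla h_R(R)=\big(\frac k2\Gamma'(R)+O(1),\,0\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $r_<=\min(|z|,R)$ and $r_>=\max(|z|,R)$, and define
\[
G=\phi_-(r_<)\,\phi_+(r_>),\qquad P=\log|z^k-R^k|-k\log r_> .
\]
Let $\mu$ be arclength on $\{|z|=R\}$ divided by $R$. Then $\Lcal G=\mu$ by Lemma \ref{Lrad}(ii), and $\Delta P=2\pi\sum_j\delta_{p_j}-k\mu$. Inside and outside the circle we have $P=\log|1-(z/R)^{\pm k}|$, respectively. Hence $\|P\|_{L^4(B_3)}\leq C$, and $P$ is bounded in $C^1$ on $\{|z|\geq R+\delta\}$.

Fix a radial cutoff $\chi$ which equals $1$ on $B_{5/2}$ and is supported in $B_3$. Set
\[
\Phi_R=kG+\chi P+\Phi',\qquad \Phi'=-\Lcal^{-1}\big(q\chi P+2\nabla\chi\cdot\nabla P+P\Delta\chi\big).
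\]
This solves the stated equation, and $\|\Phi'\|_{C^{1,1/2}(B_3)}\leq C$ by Lemma \ref{Linv}. Item (i) follows from Lemma \ref{Lrad}(ii).

On $B_{\delta/k}(R)$ we have
\[
h_R=k\,(G-\log r_>)+\log\Big|\frac{z^k-R^k}{z-R}\Big|+\Phi' .
\]
The derivative jumps of $G$ and $\log r_>$ cancel, so the first term has $C^{1,1}$ norm at most $Ck$. The second term is $\sum_{j\neq0}\log|z-p_j|$, which has $C^2$ norm at most $Ck^2$. Since $P$ depends continuously on $R$ in $L^4$, this proves (ii).

At $z=R$ the first two terms have values $k\Gamma(R)-k\log R$ and $\log k+(k-1)\log R$. Their radial derivatives there are
\[
k\phi_-'(R)\phi_+(R)=\frac k2\Big(\Gamma'(R)-\frac1R\Big)\qquad\text{and}\qquad\frac{k-1}{2R}.
\]
Adding these, and using the symmetry under conjugation, gives (iii).
\end{proof}

\section{Perturbations of the Disks}
\label{Spert}

\subsection{Definitions}
For an even function $g$ on $\Sph^1=\{e^{i\vartheta}\}$ we write $g=\sum_{j\geq0}g_j\cos j\vartheta$. If $g_0=0$, let $\Ecal g$ be its harmonic extension to $\{|\xi|\geq1\}$ which vanishes at infinity. Fix absolute constants $c_1,C_1$ with $2c_1\leq\Gamma\leq C_1/2$ on $[R_1,R_2]$.

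\begin{definition}
\label{dP}
Let $\Pcal$ be the set of quadruples $(R,t,w,\theta)$, where $R\in[R_1,R_2]$, $t\in[c_1k,C_1k]$, and $w,\theta$ are even functions on $\Sph^1$ with
\[
w_0=w_1=\theta_0=0,\qquad\|w\|_{C^{0,1/2}}\leq1/k,\qquad\|\theta\|_{C^{1,1/2}}\leq1/k .
\]
It is a compact convex subset of $\R^2\times C^0(\Sph^1)\times C^0(\Sph^1)$.
\end{definition}

Fix an element of $\Pcal$ and put $\tau=e^{-t}$. Since $\tau$ is exponentially small in $k$, we may assume $k^3\tau^{1/2}\leq1$. Define a holomorphic function $F$ on $\{|\xi|>1\}$ by
\[
F'(\xi)=\exp\sum_{j\geq2}w_j\xi^{-j},\qquad F(\xi)-\xi\to0\quad\text{as }\xi\to\infty .
\]
There is no residue, because the sum starts at $j=2$. Privalov's theorem, that harmonic conjugation is bounded on H\"older spaces, and the Schwarz lemma give
\begin{equation}
\label{EF}
\|F'-1\|_{C^{0,1/2}}\leq\frac Ck,\qquad|F(\xi)-\xi|\leq\frac{C}{k|\xi|},\qquad|F'|=e^w\ \text{ on }\Sph^1 .
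\end{equation}
In particular $F$ is injective and nonzero on $\{|\xi|\geq1\}$. It commutes with conjugation.

Let $Z=R+\tau F$. Let $K_0$ be the closed topological disk bounded by $Z(\Sph^1)$, and let $K$ be the union of its $k$ rotated copies, which are disjoint. Define a harmonic function $\psi$ outside $K_0$ by
\[
\psi\circ Z=\log|\xi|-\log|F(\xi)|-\Ecal\theta .
\]
Fix a cutoff $\eta(z)=\eta_0(k|z-R|)$ which equals $1$ on $B_{\delta/k}(R)$ and is supported in $B_{2\delta/k}(R)$. Let $\hat\psi$ be the sum of the $k$ rotated copies of $\eta\psi$. Finally, define
\[
E=\begin{cases}\Lcal\hat\psi&\text{outside }K,\\0&\text{on }K,\end{cases}
\qquad h=-\Lcal^{-1}E,\qquad\phi=\Phi_R+\hat\psi+h .
\]
Then $\phi$ is admissible, and $\Lcal\phi=0$ outside $K$. On the annulus $\mathbb A=\{1\leq|\xi|\leq3\}$,
\begin{equation}
\label{EphiZ}
\phi\circ Z=\log|\xi|-t-\Ecal\theta+A,\qquad\text{where }A=(h_R+h)\circ Z .
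\end{equation}

To express the boundary conditions, let $\tilde t$ be the mean of $A$ on $\Sph^1$, and define even functions on $\Sph^1$ by
\begin{equation}
\label{EN}
\tilde\theta=A-\tilde t,\qquad\nu=\partial_{|\xi|}(A-\Ecal\tilde\theta),\qquad N=\log(1+\nu)-\log(b\circ Z).
\end{equation}
We also set $\tilde w=N-N_0-N_1\cos\vartheta$.

\subsection{Basic estimates}

\begin{lemma}
\label{Lest}
For every element of $\Pcal$ the following hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\phi>0$ on the circle $|z|=R+\delta$.
\item $\tilde t=k\Gamma(R)+O(\log k)$ and $\|\tilde\theta\|_{C^{1,1/2}}\leq Ck\tau$.
\item $N_0=O(1)$, $N_1=\tau\big(k\Gamma'(R)+O(1)\big)$, and $\|\tilde w\|_{C^{0,1/2}}\leq C\tau$.
\end{enumerate}
Moreover, $(N_1,\tilde t,\tilde w,\tilde\theta)$ is a continuous function on $\Pcal$ with values in $\R^2\times C^0\times C^0$.
\end{lemma}
\begin{proof}
By \eqref{EF} and $\theta_0=0$, we have $|\psi|\leq C\tau/|z-R|$. Since $\psi$ is harmonic, $|\nabla\psi|\leq Ck^2\tau$ on the support of $\nabla\eta$. In
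\[
\Lcal(\eta\psi)=q\eta\psi+2\nabla\eta\cdot\nabla\psi+\psi\Delta\eta,
\]
the first term therefore has $L^4$ norm at most $C\tau^{1/2}$ outside $K_0$, and the others are bounded by $Ck^3\tau$. Summing over the $k$ disjoint supports and using Lemma \ref{Linv},
\begin{equation}
\label{Eh}
\|h\|_{C^{1,1/2}(B_3)}\leq C\|E\|_{L^4}\leq Ck^3\tau^{1/2}\leq C .
\end{equation}
Together with Lemma \ref{LLD}(i), this proves (i).

By Lemma \ref{LLD}(ii)-(iii) and \eqref{Eh}, the gradient of $h_R+h$ on $B_{4\tau}(R)$ is $(\frac k2\Gamma'(R),0)+O(1)$, and its $C^{0,1/2}$ seminorm is at most $Ck^2\leq C\tau^{-1/2}$. We compose with $Z$ and use that $F-\xi=O(1/k)$ in $C^{1,1/2}$. This gives
\begin{equation}
\label{EA}
A=\alpha+\tfrac12k\tau\,\Gamma'(R)\re\xi+O(\tau)\qquad\text{in }C^{1,1/2}(\mathbb A),
\end{equation}
where $\alpha=(h_R+h)(R)=k\Gamma(R)+O(\log k)$. Item (ii) follows.

The operator $\Ecal$ is bounded on $C^{1,1/2}$, and $\Ecal\cos\vartheta=|\xi|^{-1}\cos\vartheta$. Hence $\nu=k\tau\Gamma'(R)\cos\vartheta+O(\tau)$ in $C^{0,1/2}$. Since $k^2\tau\leq1$ and $\log(b\circ Z)=\log b(R)+O(\tau)$, we obtain
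\[
N=-\log b(R)+k\tau\,\Gamma'(R)\cos\vartheta+O(\tau)\qquad\text{in }C^{0,1/2}(\Sph^1),
\]
which proves (iii).

Finally, consider a convergent sequence in $\Pcal$. By interpolation $w$ converges in $C^{0,1/4}$, so $F$ converges locally in $C^{1,1/4}$. Then $E$ converges in $L^4$ by dominated convergence, and $A$ converges uniformly by Lemmas \ref{Linv} and \ref{LLD}(ii). Since $A$ is bounded in $C^{1,1/2}$, it converges in $C^{1,1/4}$. The last assertion follows from \eqref{EN}.
\end{proof}

\subsection{Main results}

\begin{prop}
\label{Pfix}
For some element of $\Pcal$, a constant multiple $v$ of $\phi/a$ solves \eqref{Eover} on $\Omega=\Sph^{n-1}\setminus K$. The boundary $\partial\Omega$ is real-analytic, and $v$ is regular at scale $c\tau/\sqrt n$.
\end{prop}
\begin{proof}
The proof has four steps.

\emph{Step 1: the boundary conditions.} Let $\tilde R$ be the point of $[R_1,R_2]$ nearest to $R+N_1$. By Lemma \ref{Lest},
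\[
\Jcal(R,t,w,\theta)=(\tilde R,\tilde t,\tilde w,\tilde\theta)
\]
is a continuous map of $\Pcal$ to itself, so it has a fixed point by Schauder's theorem. Lemmas \ref{Lrad}(iii) and \ref{Lest}(iii) show that $N_1>0$ when $R=R_1$ and $N_1<0$ when $R=R_2$. At the fixed point we therefore have $R_1<R<R_2$ and $N_1=0$.

Since $t=\tilde t$ and $\theta=\tilde\theta$, equation \eqref{EphiZ} shows that $\phi\circ Z=0$ and $\partial_{|\xi|}(\phi\circ Z)=1+\nu$ on $\Sph^1$. Since $N=N_0+w$, on $\partial K_0$ we have
\begin{equation}
\label{ENeu}
|\nabla\phi|=\frac{1+\nu}{\tau e^w}=\frac{e^{N_0}}{\tau}\,b .
\end{equation}
Put $\ell=\tau/\sqrt n$ and $v=\ell e^{-N_0}\phi/a$. By \eqref{Ered} and symmetry, $v$ satisfies the equation and both boundary conditions in \eqref{Eover}.

\emph{Step 2: positivity.} The quotient $\phi/\phi_-$ on $\{|z|\leq R+\delta\}\setminus K$ and the quotient $\phi/\phi_+$ on $\{|z|\geq R+\delta\}$ are well defined on the sphere by Lemma \ref{Lrad}(i). Each solves an elliptic equation without zeroth-order term. Both are positive on $\{|z|=R+\delta\}$ by Lemma \ref{Lest}(i), and the first vanishes on $\partial K$. The strong maximum principle gives $v>0$ in $\Omega$.

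\emph{Step 3: higher regularity.} The function $\Psi=\phi\circ Z$ vanishes on $\Sph^1$ and solves
\[
\Delta\Psi=-\tau^2|F'|^2(q\circ Z)\,\Psi\qquad\text{in }\mathbb A .
\]
By \eqref{EphiZ}, \eqref{EA}, and Lemma \ref{Lest}(ii), $\Psi=\log|\xi|+O(k\tau)$ in $C^{1,1/2}(\mathbb A)$. Schauder estimates bound $\Psi$ in $C^{2,1/2}$ on $\{1\leq|\xi|\leq2\}$. By \eqref{ENeu},
\[
w=\log\partial_{|\xi|}\Psi-\log(b\circ Z)-N_0 .
\]
So $w$ is bounded in $C^{1,1/2}$, and by Privalov's theorem $F$ is bounded in $C^{2,1/2}(\mathbb A)$. All these bounds are absolute. In particular $v\in C^2(\overline\Omega)$, and $\partial\Omega$ is real-analytic by \cite{KN}.

\emph{Step 4: the scale of regularity.} In the coordinate $\xi$ the quotient metric is $\ell^2(\sigma\circ Z)^2|F'|^2|d\xi|^2$. On the collar $\{1\leq|\xi|\leq2\}$, Step 3 shows that $|\nabla_\Sph v|$ is a uniformly Lipschitz function of $\xi$, and that $v\geq c\ell(|\xi|-1)$. Hence
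\begin{equation}
\label{Ereg}
|\nabla_\Sph v|\geq1-Cv/\ell
\end{equation}
on the $k$ collars. Since $v$ is superharmonic in $\Omega$, the minimum principle gives $v\geq c\ell$ on the rest of $\Omega$. After increasing $C$, the right side of \eqref{Ereg} is nonpositive there, so \eqref{Ereg} holds throughout $\Omega$.

The curve $F(\Sph^1)$ is $C^1$-close to the unit circle and has bounded curvature. Hence the distance $d$ to $\Omega$ is smooth on $K\cap\{d\leq c\ell\}$, and its Laplacian in the quotient metric is at most $C/\ell$ in absolute value. The orbit volume contributes at most $C\sqrt n\leq C/\ell$ in \eqref{Equot}, by \eqref{Elim}. Thus $v$ is regular at scale $c\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tring}]
Let $\Omega_{k,n}$ be the domain in Proposition \ref{Pfix}. It is connected and satisfies (1). Its complement is the preimage of $k$ disjoint closed disks in the principal part of the quotient. By \eqref{Elim} it fills at most a fraction $Ck\tau^2$ of the sphere, so (2) holds.

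Theorem \ref{Tcrit} applies as soon as $c\tau/\sqrt n\geq8/(n-2)$. Since $\tau\geq e^{-C_1k}$, this proves (3).

For (4), recall from \cite{CJK,JS} that stability means
\[
\int_{\{u>0\}}|\nabla\varphi|^2\geq\int_{\partial\{u>0\}}H\varphi^2\qquad\text{for all }\varphi\in C_c^\infty(\R^n\setminus\{0\}).
\]
Here $H$ is the mean curvature, taken to be positive when the zero set is convex. Take $\varphi=r^{1-n/2}\zeta(\log r)f$, where $\zeta$ is a slowly varying cutoff. In the limit, stability implies
\begin{equation}
\label{Estab}
\int_\Omega\Big(|\nabla f|^2+\frac{(n-2)^2}{4}f^2\Big)\geq\int_{\partial\Omega}Hf^2
\end{equation}
for every Lipschitz $f$ on the sphere.

Let $f(z)$ equal $1$ on $B_{2\tau}(R)$, vanish outside $B_{\tau^{3/4}}(R)$, and interpolate logarithmically in between. On its support the orbit volume is constant up to a factor $1+o(1)$ as $k\to\infty$, and we divide \eqref{Estab} by this constant. The left side is then at most $C/k+Cn\tau^{3/2}$. On the right, $H$ is the geodesic curvature of $\partial K_0$ plus $O(\sqrt n)$, and $\partial K_0$ has length $O(\ell)$ and curvature $O(1/\ell)$. By the Gauss-Bonnet theorem the right side is $2\pi+o(1)$. If $n\leq e^{c_1k}$, then $n\leq1/\tau$, and \eqref{Estab} fails for large $k$.
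\end{proof}

\section{Results for Products of Spheres}
\label{Sprod}

In this section $p\geq2$ is fixed, constants may depend on $p$, and limits are taken as $\min_im_i\to\infty$.

\subsection{The symmetries}
Let $M=\sum_im_i=n-p-1$, and let $G=\prod_iO(m_i+1)$ act on $\R^n=\prod_i\R^{m_i+1}$. The quotient map is $\pi(x)=(|x_0|,\dots,|x_p|)\in\Sph^p$. Over the set of $s\in\Sph^p$ with all $s_i>0$, it is a trivial bundle with fiber $T$. Up to a constant, the orbit volume is $\omega(s)=\prod_is_i^{m_i}$.

Let $s^*_i=\sqrt{m_i/M}$. Identify $(s^*)^\perp\subset\R^{p+1}$ isometrically with $\R^p$, and use the chart
\[
s(y)=\frac{s^*+y/\sqrt{2M}}{\sqrt{1+|y|^2/(2M)}},\qquad y\in(s^*)^\perp .
\]
Let $\tilde g$ be $2M$ times the round metric, written in this chart.

\begin{lemma}
\label{Lconv}
Each compact subset of $\R^p$ lies in the principal part of the quotient once $\min_im_i$ is large. Smoothly on compact sets,
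\[
\tilde g\to|dy|^2,\qquad\log\frac{\omega}{\omega(s^*)}\to-\frac{|y|^2}{2}.
\]
Consequently, on $G$-invariant functions, the coefficients of $\frac1{2M}(\Delta_\Sph+n-1)$ converge to those of
\[
\Lcal_\infty=\Delta-y\cdot\nabla+\tfrac12 .
\]
\end{lemma}
\begin{proof}
The claim about $\tilde g$ is clear. We have $s_i(y)>0$ when $|y_i|<\sqrt{2m_i}$, and
\[
\log\frac{\omega}{\omega(s^*)}=\sum_im_i\log\Big(1+\frac{y_i}{\sqrt{2m_i}}\Big)-\frac M2\log\Big(1+\frac{|y|^2}{2M}\Big).
\]
The linear terms cancel because $\sum_i\sqrt{m_i}\,y_i=0$. Each of the two parts then tends to $-|y|^2/4$. The last claim follows from \eqref{Equot}.
\end{proof}

\subsection{The linearized equation}
The smooth radial solutions of $\Lcal_\infty V=0$ are the multiples of
\begin{equation}
\label{Eseries}
1-\sum_{j\geq1}t_j(r),\qquad t_1=\frac{r^2}{4p},\qquad\frac{t_{j+1}}{t_j}=\frac{(4j-1)\,r^2}{4(j+1)(p+2j)} .
\end{equation}
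This function has negative derivative for $r>0$ and a unique positive zero $\rho$. Let $V$ be the multiple with $V'(\rho)=-1$. Then $V>0$ in $B_\rho$, and the equation gives
\[
V''(\rho)=-H_0,\qquad\text{where }H_0=\rho-\frac{p-1}{\rho}.
\]

\begin{lemma}
\label{Lrho}
$\rho^2<2p+4$ and $\rho^2\neq2p$.
\end{lemma}
\begin{proof}
At $r^2=2p+4$ we have $t_1>\frac12$, $t_2/t_1=\frac34$, and $t_3/t_2\geq\frac79$. So $t_1+t_2+t_3>1$, which proves the first claim.

At $r^2=2p$ we have $t_1=\frac12$, and each ratio $t_{j+1}/t_j$ is increasing in $p$. For $p=3$, the inequality $t_{j+1}/t_j\leq\frac12$ is equivalent to $(2j-3)(j-2)\geq0$. This holds for all integers $j$, and strictly for $j=1$. Thus $\sum t_j<1$ for $p\leq3$. For $p=4$,
\[
t_1+\dots+t_5=\frac12+\frac14+\frac7{48}+\frac{77}{960}+\frac{77}{1920}=\frac{1951}{1920},
\]
so $\sum t_j>1$ for $p\geq4$.
\end{proof}

\begin{lemma}
\label{Lnondeg}
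The map $\psi\mapsto(\Lcal_\infty\psi,\ \partial_r\psi-H_0\psi)$ is an isomorphism from $C^{2,1/2}(\overline B_\rho)$ to $C^{0,1/2}(\overline B_\rho)\times C^{1,1/2}(\partial B_\rho)$.
\end{lemma}
\begin{proof}
This Robin problem is Fredholm of index zero, so it suffices to show that its kernel is trivial. Expand a kernel element in spherical harmonics. Each coefficient of degree $l$ is a multiple of the solution $\psi_l=r^l+O(r^{l+2})$ of
\[
\psi''+\Big(\frac{p-1}r-r\Big)\psi'+\Big(\frac12-\frac{l(l+p-2)}{r^2}\Big)\psi=0 .
\]
We must show that $\beta_l:=\psi_l'(\rho)-H_0\psi_l(\rho)$ is never zero. For $l=0$ this holds because $\psi_0$ is a multiple of $V$.

For $l\geq1$ the power series of $\psi_l$ has nonnegative coefficients, so $\psi_l>0$ for $r>0$. The function $W=-V'$ is also positive for $r>0$, and satisfies
\[
W''+\Big(\frac{p-1}r-r\Big)W'-\Big(\frac12+\frac{p-1}{r^2}\Big)W=0,\quad W(\rho)=1,\quad W'(\rho)=H_0 .
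\]
With $\mu(r)=r^{p-1}e^{-r^2/2}$, integrating the derivative of $\mu(W\psi_l'-W'\psi_l)$ yields
\[
\mu(\rho)\,\beta_l=\int_0^\rho\Big(\frac{l(l+p-2)-(p-1)}{r^2}-1\Big)\psi_lW\mu\,dr .
\]
For $l=1$ the integrand is negative. For $l\geq3$ the numerator is at least $2p+4$, so the integrand is positive by Lemma \ref{Lrho}.

It remains to treat $l=2$. The operator $(y_1-\partial_1)\partial_2$ commutes with $\Lcal_\infty$, and the equation for $V$ gives
\[
(y_1-\partial_1)\partial_2V=\Big(\frac{pV'}r+\frac V2\Big)\frac{y_1y_2}{r^2}.
\]
So $\hat\psi=pV'/r+V/2$ is a multiple of $\psi_2$. We compute
\[
\hat\psi'(\rho)-H_0\hat\psi(\rho)=\frac p{\rho^2}-\frac12,
\]
which is nonzero by Lemma \ref{Lrho}.
\end{proof}

\subsection{Main results}
We use the following form of the inverse function theorem. Suppose maps between Banach spaces converge, in $C^1$ on a ball, to a map which vanishes at the center and has invertible derivative there. Then they eventually have zeros which converge to the center.

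\begin{proof}[Proof of Theorem \ref{Tprod}(1)]
For $w\in C^{2,1/2}(\partial B_\rho)$, define the vector field
\[
Y_w(y)=\eta(|y|)\,w(\rho y/|y|)\,\partial_r ,
\]
where $\eta$ is a fixed cutoff which vanishes near $0$ and equals $1$ near $\rho$. For small $w$, the map $\Xi_w=\mathrm{id}+Y_w$ is a diffeomorphism from $\overline B_\rho$ onto its image. Given $U\in C^{2,1/2}(\overline B_\rho)$ vanishing on $\partial B_\rho$, put $\hat U=U\circ\Xi_w^{-1}$ and
\[
\mathcal F(U,w)=\Big(\big[\tfrac1{2M}(\Delta_\Sph+n-1)\hat U\big]\circ\Xi_w,\ \ |\nabla\hat U|_{\tilde g}\circ\Xi_w\big|_{\partial B_\rho}-1\Big).
\]
This takes values in $C^{0,1/2}(\overline B_\rho)\times C^{1,1/2}(\partial B_\rho)$. By Lemma \ref{Lconv}, $\mathcal F$ converges in $C^1$ near $(V,0)$ to the map $\mathcal F_\infty$ defined using $\Lcal_\infty$ and the Euclidean metric, and $\mathcal F_\infty(V,0)=0$.

For a variation $(\dot U,\dot w)$, set $\psi=\dot U-Y_{\dot w}\cdot\nabla V$. Then $\psi=\dot w$ on $\partial B_\rho$, so $(\dot U,\dot w)\mapsto\psi$ is an isomorphism onto $C^{2,1/2}(\overline B_\rho)$. Since $V'(\rho)=-1$ and $V''(\rho)=-H_0$,
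\[
D\mathcal F_\infty(V,0)(\dot U,\dot w)=\big(\Lcal_\infty\psi,\ -(\partial_r\psi-H_0\psi)\big),
\]
which is invertible by Lemma \ref{Lnondeg}. Thus $\mathcal F$ has zeros $(U,w)\to(V,0)$.

Because $U$ vanishes on $\partial B_\rho$ and is $C^2$-close to $V$, we have $U\geq c(\rho-|y|)$. Hence $v=(\hat U\circ\pi)/\sqrt{2M}$ solves \eqref{Eover} on $\Omega=\pi^{-1}(\Xi_w(B_\rho))$. The boundary is analytic by \cite{KN}, and $\overline\Omega$ is diffeomorphic to $\overline{\B}{}^p\times T$.

The uniform $C^2$ bound on $\hat U$ gives $|\nabla\hat U|_{\tilde g}\geq1-C\hat U$, that is, $|\nabla v|\geq1-C\sqrt n\,v$. The hypersurface $\Xi_w(\partial B_\rho)$ is $C^2$-close to a round sphere. By Lemma \ref{Lconv} and Section \ref{ssSym}, the distance $d$ to $\Omega$ is therefore smooth on $K\cap\{d\leq c/\sqrt n\}$, and $|\Delta d|\leq C\sqrt n$ there. So $v$ is regular at scale $c/\sqrt n$. This exceeds $8/(n-2)$ when $m_*$ is large, and Theorem \ref{Tcrit} applies.
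\end{proof}

\begin{proof}[Proof of Theorem \ref{Tprod}(2)]
By Section \ref{ssSym}, we seek a hypersurface $\Sigma'\subset\R^p$ which is stationary for $\int_{\Sigma'}\omega$ in the metric $\tilde g$. By Lemma \ref{Lconv} the limit equation is the self-shrinker equation $H=y\cdot\nu$, which is solved by $\Sigma_0=\partial B_{\sqrt{p-1}}$. Its linearization there is $-(\Delta_{\Sigma_0}+2)$. The eigenvalues of $-\Delta_{\Sigma_0}$ are
\[
\frac{l(l+p-2)}{p-1}=0,\ 1,\ \frac{2p}{p-1},\ \dots,
\]
and none equals $2$. The inverse function theorem therefore gives stationary hypersurfaces $\Sigma'$ converging to $\Sigma_0$ in $C^{4,1/2}$. Then $\Sigma=\pi^{-1}(\Sigma')$ is a smooth embedded minimal hypersurface diffeomorphic to $\Sph^{p-1}\times T$.

Let $d$ be the signed distance to $\Sigma$. On a fixed neighborhood of $\Sigma_0$, the function $\sqrt{2M}\,d$ is smooth and bounded in $C^3$ as a function of $y$. By \eqref{Equot} and Lemma \ref{Lconv}, $\Delta d/\sqrt{2M}$ is then uniformly Lipschitz in $y$. It vanishes on $\Sigma'$ by minimality. Hence $|\Delta d|\leq Cn|d|$ on $\{|d|\leq c/\sqrt n\}$. For large $n$ we have $Cn\leq\kappa^2$ and $2/\kappa\leq c/\sqrt n$, so Proposition \ref{Parea} applies.
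\end{proof}

\begin{proof}[Proof of Corollary \ref{Ccount}]
Fix $p\geq2$. For large $n$ there are at least $c\,n^p$ multisets $\{m_0,\dots,m_p\}$ with $m_i\geq m_*$ and sum $n-p-1$. The Poincar\'e polynomial of $\Sph^{p-1}\times T$ is $(1+t^{p-1})\prod_i(1+t^{m_i})$, which determines the multiset. Theorem \ref{Tprod} thus gives at least $c\,n^p$ homotopy types for each of the two problems, and $p$ is arbitrary.
\end{proof}

\end{document}
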